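\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\e}{\mathbf e}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\kk}{\mathsf k}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cs}{\overset{s}{\leftrightarrow}}
\newcommand{\ct}{\overset{t}{\leftrightarrow}}
\newcommand{\oa}{\overline\alpha}
\newcommand{\ua}{\underline\alpha}

\title{Mass scaling and hyperscaling of the near-critical\\ Ising model in dimension three}
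\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Ising model on $\Z^3$ in a full neighbourhood of its critical point, ordered phase included. We show that the truncated two-point function is comparable to the critical one below an explicit length $\ell(\beta,h)$, and decays at rate of order $1/\ell(\beta,h)$ above it. In particular, the correlation lengths at $\beta_c+\theta$ and $\beta_c-\theta$ are comparable. We also determine the susceptibility, the magnetisation, the surface tension and the specific heat up to constants, in terms of critical correlations. No critical exponent is assumed to exist. If $\eta$ and $\nu$ do exist, the scaling and hyperscaling relations follow on both sides of $\beta_c$. The proof starts from recent estimates at $\beta_c$, and rests on a gluing theorem for two-arm events in a percolation representation of a pair of Ising configurations.
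\end{abstract}

\section{Introduction}

Let $\la\cdot\ra_{\beta,h}$ be the infinite-volume plus state of the Ising model on $\Z^3$, with formal weight
\begin{equation}
\exp\Big(\beta\sum_{xy\in E(\Z^3)}\sigma_x\sigma_y+h\sum_x\sigma_x\Big),\qquad \beta,h\ge0,
\end{equation}
and let $\beta_c$ be the critical point; see \cite{FV} for background. Write $\la F;F'\ra$ for a covariance and $\sigma_e=\sigma_x\sigma_y$ if $e=xy$. The magnetisation, the susceptibility and the correlation length are
\begin{equation}
M=\la\sigma_0\ra_{\beta,h},\qquad \chi=\sum_x\la\sigma_0;\sigma_x\ra_{\beta,h},\qquad
\xi^{-1}=-\lim_{n\to\infty}\frac1n\log\la\sigma_0;\sigma_{n\e_1}\ra_{\beta,h}.
\end{equation}
At $h=0$, the specific heat and the surface tension are
\begin{equation}
\mathcal C(\beta)=\sum_{f\in E(\Z^3)}\la\sigma_0\sigma_{\e_1};\sigma_f\ra_{\beta,0},\qquad
\tau(\beta)=\lim_{N\to\infty}\lim_{N'\to\infty}\frac1{(2N+1)^2}\log\frac{Z^{++}}{Z^{+-}}.
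\end{equation}
Here $Z^{++}$ and $Z^{+-}$ are the partition functions of $[-N',N']\times[-N,N]^2$ with plus and Dobrushin boundary conditions (plus where $x_1\ge0$, minus elsewhere).

Scaling theory \cite{Wid,Fis} asserts that a single length governs all these quantities near $(\beta_c,0)$. Below this length the model should look critical. A box of this size should carry a singular free energy of order one, a property known as hyperscaling and expected only below four dimensions. The length should also be of the same order on the two sides of $\beta_c$. This paper proves these predictions for $d=3$, in the form stated below.

\medskip
\noindent\textbf{Notations.} Let $|\cdot|$ be the maximum norm, $\Lambda_r=\{|z|\le r\}$ and $\partial\Lambda_r=\{|z|=r\}$. A \emph{cube} of radius $r\ge1$ is a set $Q=z+\Lambda_r$, and $\mu Q=z+\Lambda_{\mu r}$. Integer parts are omitted. The symbols $c,C,\lesssim,\asymp$ refer to absolute positive constants, unless a subscript says otherwise.

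\subsection{The near-critical regime}

In the plane, Kesten \cite{Kes} derived the scaling relations for Bernoulli percolation, and Duminil-Copin and Manolescu \cite{DM} did so for the random-cluster model. The planar Ising mass in a field was determined in \cite{CJN}. For $d\ge4$ and $\beta\le\beta_c$, Panis \cite{Pan} proved that $\xi^{-1}=\max((\beta_c-\beta)^{1/2},h^{1/3})^{1+o(1)}$, building on \cite{AF,DP}. These arguments rely on planarity or on mean-field bounds, and neither is available on $\Z^3$.

The critical point of the three-dimensional model has recently become accessible. Huang, and Chang, Liu, Ma and Xu, bounded the bubble diagram at every scale. Li, Mei and Xia \cite{LMX} deduced the order of the one-arm probabilities and of $M(\beta_c,h)$. The two estimates that we take from these works are recalled in Theorem~\ref{thm:input}. For $\beta>\beta_c$, the surface tension is positive \cite{LP} and truncated correlations decay exponentially \cite{DGR,GPPS}, but those results do not identify the order of $\tau$ or $\xi$ as $\beta\downarrow\beta_c$.

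\subsection{Statement of the results}

All our estimates are expressed through the critical spin and energy correlations
\begin{equation}
g(r)=\la\sigma_0\sigma_{r\e_1}\ra_{\beta_c,0},\qquad
\Delta(r)=\la\sigma_0\sigma_{\e_1};\sigma_{r\e_2}\sigma_{r\e_2+\e_1}\ra_{\beta_c,0}^{1/2}.
\end{equation}
With $\min\emptyset=\infty$, define the thermal and magnetic lengths
\begin{equation}
L(\theta)=\min\{r\ge1:\theta r^3\Delta(r)\ge1\},\qquad
L'(h)=\min\{r\ge1:hr^3\sqrt{g(r)}\ge1\},
\end{equation}
and set $\ell=\ell(\beta,h)=L(|\beta-\beta_c|)\wedge L'(h)$. The following statements hold for all $(\beta,h)\ne(\beta_c,0)$ with $h\ge0$ in a neighbourhood of $(\beta_c,0)$.

\begin{Thm}\label{thm:main}
For every $x\in\Z^3$,
\begin{equation}
c\,g(|x|)\,e^{-C|x|/\ell}\le\la\sigma_0;\sigma_x\ra_{\beta,h}\le C\,g(|x|)\,e^{-c|x|/\ell}.
\end{equation}
Consequently $\xi\asymp\ell$ and $\chi\asymp\ell^3g(\ell)$. In particular,
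\begin{equation}
\xi(\beta_c+\theta,0)\asymp\xi(\beta_c-\theta,0),\qquad \chi(\beta_c+\theta,0)\asymp\chi(\beta_c-\theta,0).
\end{equation}
\end{Thm}

\begin{Thm}\label{thm:thermo}
One has $M\asymp\sqrt{g(\ell)}$ if $\beta\ge\beta_c$, and $M\asymp h\ell^3g(\ell)$ if $\beta\le\beta_c$. At $h=0$,
\begin{equation}
\tau(\beta)\asymp\ell^{-2}\quad(\beta>\beta_c),\qquad
\mathcal C(\beta)\asymp\sum_{1\le r\le\ell}r^2\Delta(r)^2\quad(\beta\ne\beta_c).
\end{equation}
\end{Thm}

Thus $\tau\xi^2$ and $\chi/(M^2\xi^3)$ stay bounded away from $0$ and $\infty$ as $\beta\downarrow\beta_c$. In terms of exponents, the theorems read as follows.

\begin{Coro}\label{cor:exp}
Assume that $g(r)=r^{-1-\eta+o(1)}$, and that $\xi(\beta,0)=\theta^{-\nu+o(1)}$ on one side of $\beta_c$, where $\theta=|\beta-\beta_c|$. Then the same holds on the other side, and at $h=0$,
\begin{gather*}
\chi=\theta^{-(2-\eta)\nu+o(1)},\qquad \mathcal C=\theta^{-\max(2-3\nu,0)+o(1)}\qquad\text{on both sides},\\
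M=\theta^{(1+\eta)\nu/2+o(1)},\qquad \tau=\theta^{2\nu+o(1)}\qquad\text{for }\beta>\beta_c.
\end{gather*}
The assumption on $g$ alone gives $\xi(\beta_c,h)=h^{-2/(5-\eta)+o(1)}$ and $\chi=\xi^{2-\eta+o(1)}$.
\end{Coro}

\begin{Rem}
Together with the identity $\delta=(5-\eta)/(1+\eta)$ of \cite{LMX}, this is the case $d=3$ of the scaling relations discussed in \cite{Pan}. We do not prove that $\eta$ or $\nu$ exists.
\end{Rem}

\subsection{Strategy of proof}

As in \cite{Kes,DM}, we show that the critical estimates are stable below $L(\theta)$ and break down above it. This requires comparing the influence of one edge with that of a whole cube, uniformly in the surrounding graph. With two copies of the model, the influence of an edge is the probability of two arms of different colours. The main step is to glue such arms across a shell. Two devices replace planarity. We separate the arms by revealing a random-current cluster inside one of them. We then extend them one at a time, using the colours to shield the first extension from the second.

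Beyond $L(\theta)$, the gluing theorem yields a scale-invariant form of an inequality of Lebowitz \cite{Leb}. It forces exponential decay at $\beta_c-\theta$, and order in a slab of width $O(L(\theta))$ at $\beta_c+\theta$. The mass gap in a field comes from the concavity of the magnetisation. In the ordered phase the same argument applies, with an ordered slab in the role of the field.

\medskip
\noindent\textbf{Organisation of the paper.} Section~\ref{sec:prelim} collects known results. Section~\ref{sec:harnack} proves mixing and a Harnack inequality at stable scales. Section~\ref{sec:colour} contains the gluing theorem, and Section~\ref{sec:stab} identifies the stable scales. Larger scales are treated in Section~\ref{sec:beyond}, and Section~\ref{sec:end} concludes.

\section{Preliminaries}\label{sec:prelim}

We work on finite graphs $H=(V,E)$ with couplings $J_e\ge0$. Estimates pass to infinite volume by taking limits. Fields and plus boundary conditions are encoded by a ghost vertex $\fg$ with $\sigma_\fg=1$. Write
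\[
G(x,y)=G_x(y)=\la\sigma_x\sigma_y\ra,\qquad G\kappa=\sum_u\kappa_uG_u,\qquad
\mathcal K(ab;xy)=\la\sigma_a\sigma_b;\sigma_x\sigma_y\ra .
\]
Thus $\mathcal K(e;xy)=\partial_{J_e}G(x,y)$. Let $m_x=\la\sigma_x\ra$. We write $\la\cdot\ra^{+U}$ and $m^U_x$ when the spins of $U$ are pinned to $+1$, and $G^{/U}$ when $U$ is contracted to one vertex.

\subsection{Correlation inequalities}

We use the Griffiths and FKG inequalities freely, as well as the following facts.

\emph{The GHS inequality} \cite{GHS}. In a nonnegative field, $\la\sigma_x;\sigma_y\ra$ decreases when the field is raised or spins are pinned. In particular,
\begin{equation}\label{eq:ghs}
\la\sigma_x\sigma_y\ra^{+U}\le G(x,y)+m_x^Um_y^U .
\end{equation}
Also, $m_x$ is concave along nonnegative field directions, and $m^U_x-m_x$ decreases when the field is raised or other spins are pinned. Hence $U\mapsto m^U_x-m_x$ is submodular and subadditive.

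\emph{The Lebowitz inequality} \cite{Leb74}: $\mathcal K(ab;xy)\le G(a,x)G(b,y)+G(a,y)G(b,x)$.

\emph{The Ding--Song--Sun inequality} \cite[Corollary 1.3]{DSS}. In a field of arbitrary signs, $\la\sigma_x;\sigma_y\ra$ is at most the zero-field value of $G(x,y)$.

\emph{Random currents.} Let $\mathcal X$ be the cluster of $x$ in the sum of two independent currents with sources $\{x,y\}$ and $\emptyset$. By the switching lemma and \cite[Proposition A.3]{ADC}, whose proof applies to any finite graph,
\begin{equation}\label{eq:adc}
\begin{aligned}
G(x,y)\,\mathbb P[u\in\mathcal X]&=G(x,u)G(u,y),\\
G(x,y)\,\mathbb P[u,v\in\mathcal X]&\le G(x,u)G(u,v)G(v,y)+G(x,v)G(v,u)G(u,y).
\end{aligned}
\end{equation}

\emph{Reflections.} If a lattice reflection $y\mapsto\bar y$ preserves the model and $x,y$ are on the same side of it, then $G(x,\bar y)\le G(x,y)$ \cite{MMS}. We call this MMS. On $\Z^3$ it gives $G(0,\|x\|_1\e_1)\le G(0,x)\le G(0,|x|\e_1)$. By reflection positivity, if $f$ is finitely supported and positive definite on $\Z^2$, there is a positive measure $\rho_f$ such that
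\begin{equation}\label{eq:spec}
\sum_wf(w)\la\sigma_0;\sigma_{(k,w)}\ra_{\beta,h}=\int_{[0,1]}a^k\,\mathrm d\rho_f(a),\qquad k\ge0 .
\end{equation}

\subsection{Critical estimates}

Let $\pi_\beta(r)=\la\sigma_0\ra^+_{\Lambda_r,\beta}$, with plus spins outside $\Lambda_r$, and let $G_c$ be the critical two-point function on $\Z^3$.

\begin{Thm}[{\cite[(UB) and Proposition 1.3]{LMX}}]\label{thm:input}
For $r\ge1$,
\[
\sum_{x\in\Lambda_r}G_c(0,x)^2\lesssim r^3g(r)^2,\qquad \pi_{\beta_c}(r)\asymp\sqrt{g(r)}.
\]
\end{Thm}

The first bound is the one due to Huang and to Chang, Liu, Ma and Xu; we use it as recorded in \cite{LMX}. It implies
\begin{equation}\label{eq:reg}
(r/R)^{3/2}\lesssim g(R)/g(r)\lesssim r/R,\qquad 1\le r\le R .
\end{equation}
Indeed, the bubble increases with $r$ and is at least $cr^3g(r)^2$ by MMS, which gives the lower bound. By Cauchy--Schwarz and MMS, $\chi_r:=\sum_{x\in\Lambda_r}G_c(0,x)\asymp r^3g(r)$. The upper bound is then the sliding-scale infrared bound $\chi_R/R^2\lesssim\chi_r/r^2$ of \cite[Theorem 5.6]{ADC}.

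\subsection{Stable scales}

\begin{Def}
Let $0\le\theta\le\beta_c/2$ and $R\ge1$. The pair $(\theta,R)$ is \emph{stable} if
\begin{equation}\label{eq:stable}
\pi_{\beta_c+\theta}(r)\le2\pi_{\beta_c}(r)\quad(r\le R),\qquad
\la\sigma_u\sigma_v\ra^+_{\Lambda_R,\beta_c-\theta}\ge\tfrac12G_c(u,v)\quad(u,v\in\Lambda_R).
\end{equation}
Given such a pair, a cube of radius at most $R$ is \emph{clean} in $H$ if the edges of $H$ meeting it are exactly the lattice edges, with couplings in $[\beta_c-\theta,\beta_c+\theta]$. The rest of $H$ is arbitrary, and vertices outside the cube may be identified. A cube is \emph{subclean} if it is obtained from a clean one by deleting vertices.
\end{Def}

Every pair $(0,R)$ is stable. From now to the end of Section~\ref{sec:colour}, a stable pair is fixed. No constant depends on it, or on $H$.

\begin{Lem}\label{lem:basic}
There is $\lambda_0$ such that, if $Q$ has radius $r$ and $\lambda_0Q$ is clean, then $g(r)\lesssim G(u,v)\lesssim g(|u-v|)$ for $u,v\in Q$.
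\end{Lem}

\begin{proof}
For the upper bound, pin the complement of two disjoint cubes centred at $u$ and $v$. For the lower bound, Griffiths' inequality, \eqref{eq:ghs} and \eqref{eq:stable} give $G(u,v)\ge\frac12G_c(u,v)-Cg((\lambda_0-1)r)$. Conclude with \eqref{eq:reg}.
\end{proof}

\section{Mixing and a Harnack inequality}\label{sec:harnack}

The ideas of this section come largely from the critical theory. Changing couplings at fixed spin means is taken from \cite{LMX}, and the first step of Proposition~\ref{prop:rho} follows their Proposition 3.1. As explained there, compensating fields on a separator also appear in the work of Chang, Liu, Ma and Xu, and capacity estimates for currents in that of Huang. We give proofs because we need the results off criticality and with arbitrary surroundings.

\subsection{Inequalities on finite graphs}

\begin{Lem}\label{lem:dom}
If $\kappa\ge0$ and $G\kappa\le G_y$ on the support of $\kappa$, then $G\kappa\le2G_y$ everywhere.
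\end{Lem}

\begin{proof}
We may assume that $H$ is connected. Fix $x$ and let $T=\sum_{u\in\mathcal X}\kappa_u/G(u,y)$. By \eqref{eq:adc}, $\mathbb E[T]=G\kappa(x)/G(x,y)$ and $\mathbb E[T^2]\le2\mathbb E[T]$. Hence $\mathbb E[T]\le2$.
\end{proof}

For $m\in[-1,1]^V$, let $\Phi_H(m)=\sup_h\{h\cdot m-\log\la e^{h\cdot\sigma}\ra\}$. This is the least relative entropy, with respect to the zero-field measure, of a law with means $m$.

\begin{Lem}\label{lem:leg}
If $H'$ is obtained by deleting the edges $uv$ with $m_um_v\le0$, then $\Phi_{H'}(m)\le\Phi_H(m)$.
\end{Lem}

\begin{proof}
By continuity along the segment from $0$ to $m$, assume $m\in(-1,1)^V$. If $h$ is the field producing the means $m$, then $\partial_{J_{uv}}\Phi(m)=G(u,v)-\la\sigma_u;\sigma_v\ra_h-m_um_v$. By the Ding--Song--Sun inequality this is at least $-m_um_v$.
\end{proof}

\begin{Lem}\label{lem:sep}
Suppose that every path from $x$ to $y$ meets $B$. For a probability measure $\nu$ on $V$, let $c_x(\nu)=G\nu(x)\max_BG_x/\min_BG\nu$. Then, for all $\nu,\nu'$,
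\begin{equation}
G(x,y)\le4\sqrt{c_x(\nu)c_y(\nu')}.
\end{equation}
\end{Lem}

\begin{proof}
Write $\|\kappa\|^2=\kappa\cdot G\kappa$. Let $\kappa^x$ minimise $\frac12\|\kappa\|^2-G\kappa(x)$ among $\kappa\ge0$ supported on $B$. Then $G\kappa^x\ge G_x$ on $B$, with equality on the support. Thus $\|\kappa^x\|^2\le\max_BG_x\sum_u\kappa^x_u$. Integrating Lemma~\ref{lem:dom} against $\nu$ bounds the last sum and gives $\|\kappa^x\|^2\le2c_x(\nu)$. Define $\kappa^y$ likewise.

For $a>0$ set $\varphi=a\delta_x+a^{-1}\delta_y$, $\kappa=a\kappa^x+a^{-1}\kappa^y$ and $f=G(\varphi-\kappa)$. Then $f\le0$ on $B$. Delete the edges $uv$ with $f_uf_v\le0$, and call $G'$ the new two-point function. Expanding Lemma~\ref{lem:leg} at $m=\varepsilon f$ to second order,
\[
\|\varphi-\kappa\|^2=f\cdot G^{-1}f\ge f\cdot G'^{-1}f\ge2\psi\cdot f-\psi\cdot G'\psi\qquad\text{for every }\psi .
\]
Take $\psi=\varphi\mathbf 1_{f>0}$. If $f_x,f_y>0$, then $G'(x,y)=0$. In all cases the right side is therefore at least $2\varphi\cdot f-a^2-a^{-2}$. Expanding gives $2G(x,y)\le\|\kappa\|^2\le(a\|\kappa^x\|+a^{-1}\|\kappa^y\|)^2$. Optimise over $a$.
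\end{proof}

\subsection{Mixing}

If $\mu Q$ is subclean, contract $Q$ to a vertex $p$ and the complement of $\mu Q$ to a vertex $q$. Let $\varrho(\mu)$ be the supremum of $G(p,q)$ over all such graphs and all stable pairs.

\begin{Prop}\label{prop:rho}
$\varrho(\mu)\to0$ as $\mu\to\infty$.
\end{Prop}

\begin{proof}
By monotonicity, take $Q=\Lambda_r$, $N=\mu r\le R$, and the free measure $\sP$ on $\Lambda_{N+1}$ at $\beta_c+\theta$. Let $U=\Lambda_r\cup\partial\Lambda_{N+1}$ and $A=\Lambda_{N/4}\setminus\Lambda_{4r}$. We first show that
\begin{equation}\label{eq:psi}
\sP^{+U}[\mathcal E]\lesssim\sP[\mathcal E]\qquad\text{for all events $\mathcal E$ depending on }A .
\end{equation}

The set $B=\partial\Lambda_{2r}\cup\partial\Lambda_{N/2}$ separates $U$ from $A$. Let $\sP'=\sP^{+(U\cup A)}$. On a component of $B$ of radius $\rho$, the $\sP'$-means are at most $C\sqrt{g(\rho)}$, and pair correlations are at least $G_c$. By \eqref{eq:reg}, $B$ can be cut into boundedly many patches such that each nonnegative combination $X$ of the spins of a patch satisfies $\sP'[X]^2\le\sP'[X^2]/12$. The Lebowitz inequality gives $\sP'[X^4]\le3\sP'[X^2]^2$, so $\sP'[|X|]^2\ge\sP'[X^2]/3$. Hence the negative part of $X$ has mean at least $\sP'[|X|]/4$, and $\sP'[X\le0]\ge1/48$. (If $\rho$ is bounded, use single sites, for which $\sP'[X\le0]\ge c$.) By FKG, $\sP'[e^{-h\cdot\sigma}]\ge c$ for every $h\ge0$ supported on $B$.

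By convex duality, there is a law of relative entropy at most $C$ with respect to $\sP'$ whose means $m$ are nonpositive on $B$. In the graph $H'$ of Lemma~\ref{lem:leg}, $U$ and $A$ are disconnected. That lemma and Griffiths' inequality give
\[
-\log\big(\sP[\sigma|_U\equiv1]\,\sP[\sigma|_A\equiv1]\big)\le\Phi_{H'}(m)\le\Phi_H(m)\le C-\log\sP[\sigma|_{U\cup A}\equiv1].
\]
The density of $\sP^{+U}$ with respect to $\sP$ on $A$ is increasing, so \eqref{eq:psi} follows.

Let $r_k=4^kr$, and let $n$ be maximal with $2r_n\le N/4$. For $1\le k\le n$, let $X_k$ be the average spin in $\Lambda_{2r_k}\setminus\Lambda_{r_k}$, divided by $\sqrt{g(r_k)}$. The upper bound in Lemma~\ref{lem:basic}, whose proof applies here, and \eqref{eq:reg} give $\sP[X_kX_l]\lesssim2^{-|k-l|}$. By \eqref{eq:psi}, $\sP^{+U}[\sum_kX_k]\lesssim\sqrt n$. So there are $k$ and $v\in\Lambda_{2r_k}\setminus\Lambda_{r_k}$ with $m_v^U\lesssim\sqrt{g(r_k)/n}$. In the contracted graph, $G_p,G_q\le m^U$. On $\partial\Lambda_{r_k}$ we have $m^U\lesssim\sqrt{g(r_k)}$ and $G_v\gtrsim g(r_k)$. Lemma~\ref{lem:sep} with $\nu=\nu'=\delta_v$ yields $G(p,q)\lesssim n^{-1/2}$.
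\end{proof}

Fix an absolute constant $\lambda\ge100\lambda_0$ such that $\varrho(\lambda/2)\le1/4$ and such that $\varrho(\lambda/2)$ is small enough for the proof of Proposition~\ref{prop:harnack}(iii). Set $K=\lambda^{10}$.

\begin{Coro}[Mixing]\label{cor:mix}
If $\lambda Q$ is subclean, the conditional law of $\sigma|_Q$ given the spins outside $\lambda Q$ depends on those spins only through a bounded factor.
\end{Coro}

\begin{proof}
Let $Z(\zeta,\zeta')$ be the partition function of $\lambda Q\setminus Q$ with spins $\zeta$ inside and $\zeta'$ outside. It is log-supermodular, so
\[
1\le\frac{Z(\zeta,\zeta')Z(-,-)}{Z(\zeta,-)Z(-,\zeta')}\le\frac{Z(+,+)Z(-,-)}{Z(+,-)Z(-,+)}\le\Big(\frac{1+\varrho(\lambda)}{1-\varrho(\lambda)}\Big)^2.\qedhere
\]
\end{proof}

\subsection{The Harnack inequality}

\begin{Prop}\label{prop:harnack}
Work at zero field. Let $Q$ have radius $r$, let $\lambda^3Q$ be clean, and let $x,y\notin\lambda^3Q$. For $u,v\in Q$,
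\[
\textup{(i)}\ G(x,u)\asymp G(x,v),\qquad
\textup{(ii)}\ G(x,y)\gtrsim\frac{G(x,u)G(y,u)}{g(r)},\qquad
\textup{(iii)}\ m_x^Q\lesssim\frac{G(x,u)}{\sqrt{g(r)}} .
\]
\end{Prop}

\begin{proof}
For (i) and (ii) we use only $\lambda Q$. Let $Q'$ have radius $\rho$, with $2\lambda_0Q'$ clean. We have $G\mathbf 1_{Q'}\lesssim\rho^3g(\rho)$ on $Q'$. Lemma~\ref{lem:dom}, applied to a multiple of $\mathbf 1_{Q'}$, gives for all vertices $x,z$
\begin{equation}\label{eq:weak}
G(x,z)\gtrsim\min_{Q'}G_x\,\min_{Q'}G_z/g(\rho).
\end{equation}
Thus (ii) follows from (i). Taking $z\in2Q'$, we also get $\min_{2Q'}G_x\ge2^{-a}\min_{Q'}G_x$ for an absolute $a$.

Let $d(b)$ be the distance from $b$ to the complement of $2Q$, and let $b\in2Q$ maximise $d(b)^aG_x(b)$. Set $\rho=1\vee\lfloor d(b)/2\rfloor$ and $Q'=b+\Lambda_\rho$. We claim that $G_x(b)\lesssim G_x(v)$ for all $v\in Q'$. For $\rho=1$ this is Griffiths' inequality. Otherwise $\max_{Q'}G_x\le2^aG_x(b)$, and Lemma~\ref{lem:sep} with $y=b$, $B=\partial Q'$, $\nu=\delta_v$ and $\nu'$ a point mass on $B$ gives $G_x(b)^2\lesssim G_x(b)G_x(v)$. This proves the claim. Doubling $Q'$ until it covers $Q$, we obtain
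\[
r^a\max_QG_x\le d(b)^aG_x(b)\lesssim\rho^a\min_{Q'}G_x\lesssim r^a\min_QG_x ,
\]
which is (i).

For (iii), contract $Q$ to $p$, and let $m=m_x^Q=G^{/Q}(x,p)$, $B=\partial(\lambda Q)$ and $\varrho=\varrho(\lambda/2)$. For $b\in B$, contracting the complement of $\frac\lambda2Q\cup(b+\Lambda_{\lambda r/4})$ shows that $G^{/Q}(p,b)\le C\varrho\sqrt{g(\lambda r)}$. By \eqref{eq:ghs}, $G^{/Q}(x,b)\le G(x,b)+mG^{/Q}(p,b)$. Lemma~\ref{lem:sep} with point masses on $B$ gives
\[
m\le C\max_BG_x/\sqrt{g(\lambda r)}+C\varrho^2m,
\]
where $C$ does not depend on $\lambda$. We choose $\lambda$ so that $C\varrho^2\le1/2$, and apply (i) to $\lambda Q$.
\end{proof}

\section{The two-colour representation and two-arm events}\label{sec:colour}

\subsection{Definition and first properties}

We use the graphical representation of a pair of Ising configurations; see \cite{PV,CMR} and, for its relation to currents, \cite{AHL}. Given $\kk:V\to[-\infty,\infty]$, weight two independent configurations by $\exp(\sum_v\kk_v\sigma_v\sigma'_v)$. Set $s=(\sigma+\sigma')/2$ and $t=(\sigma-\sigma')/2$. A vertex is \emph{red} if $s_v\ne0$ and \emph{blue} if $t_v\ne0$. Open each edge $uv$ with $(s_u,t_u)=(s_v,t_v)$ independently with probability $1-e^{-4J_{uv}}$. Call the joint law $\bP$, and write $\cs$ and $\ct$ for connections by red and blue open paths.

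Given the colours, $s$ and $t$ are independent Ising models with couplings $2J$ on the red and blue subgraphs, coupled to their FK configurations. In particular the clusters carry independent uniform signs. By default $\kk=0$, and \emph{we always require $\kk=0$ on clean and subclean cubes}. A ghost is a vertex with $\kk=+\infty$ and sign $+$.

\medskip
\noindent\emph{Monotonicity.} Order configurations so that red vertices and red edges count positively, and blue edges negatively. The red set $S$ has weight $e^{2\sum_{v\in S}\kk_v}Z_SZ_{V\setminus S}$, where $Z$ denotes the partition function at $2J$. This is log-supermodular by Griffiths' inequality. Given $S$, the edges are positively associated and stochastically increasing in $S$. Hence $\bP$ is positively associated. Making a vertex red, or identifying two red vertices, tilts $\bP$ by an increasing function. The same holds for blue, with a decreasing function.

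\medskip
\noindent\emph{Markov property.} To \emph{condition outside $W$} is to reveal the colours in $V\setminus W$ and the edges with both ends there. The rest is a model of the same type, with open edges contracted, closed ones deleted, and $\kk=\pm\infty$ outside $W$.

\medskip
\noindent\emph{Mixing and blocking.} Let $\lambda Q$ be subclean. By Corollary~\ref{cor:mix}, events in $Q$ and events outside $\lambda Q$ are independent up to a bounded factor. Also, modifying the model in one of these regions changes the law in the other by a bounded factor. Finally, for either colour,
\begin{equation}\label{eq:block}
\bP[\text{a path of that colour joins $Q$ to the complement of }\mu Q]\le2\varrho(\mu)
\end{equation}
if $\mu Q$ is subclean. Indeed, give that colour to $Q$ and to the complement of $\mu Q$, and contract them to $p$ and $q$. The probability increases, and becomes $2G(p,q)/(1+G(p,q)^2)$.

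\medskip
\noindent\emph{Correlations.} We have $\la\sigma_x;\sigma_y\ra=2\bE[t_xt_y]=2\bP[x\ct y]$. Differentiating gives $\partial_{h_z}\bE[t_xt_y]=2\bE[t_xt_ys_z]-2m_z\bE[t_xt_y]$, so
\begin{equation}\label{eq:dlog}
\partial_{h_z}\log\la\sigma_x;\sigma_y\ra\ge-2m_z .
\end{equation}
For $\kk\equiv0$, treating any ghost as an ordinary vertex, set $p(ab;xy)=\bP[a\cs x,\,b\ct y]=\bE[s_at_bs_xt_y]$. Expanding in $\sigma,\sigma'$,
\begin{equation}\label{eq:p}
\begin{aligned}
\mathcal K(ab;xy)&=4\big(p(ab;xy)+p(ab;yx)\big),\\
G(a,x)G(b,y)-G(a,y)G(b,x)&=4\big(p(ab;xy)-p(ab;yx)\big).
\end{aligned}
\end{equation}
The first quantity dominates the second, an inequality of Lebowitz \cite{Leb}.

Revealing a red cluster favours blue vertices along its boundary. The next lemma provides a smaller red set without this defect.

\begin{Lem}\label{lem:skeleton}
Conditionally on $a\cs o$, there is a random set $\mathcal S\ni a,o$, connected by open red edges, given which the blue configuration has the law of the model on $H\setminus\mathcal S$.
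\end{Lem}

\begin{proof}
Given the colours, the red FK configuration conditioned on $a\cs o$ is the trace of a current with sources $\{a,o\}$, together with independent Bernoulli edges \cite[Theorem 3.2]{ADTW}. Let $\mathcal S$ be the cluster of $a$ in this current. In the joint weight of the colours, the red current and the blue edges, an edge leaving $\mathcal S$ contributes $1$, whatever the colour of its other end. The current is sourceless off $\mathcal S$. Summing over it there leaves the weight of the model on $H\setminus\mathcal S$.
\end{proof}

\subsection{Gluing along chains}

A \emph{chain} is a sequence of cubes $Q_1,\dots,Q_n$ in which consecutive cubes intersect and have radii within a factor $2$. Its \emph{tube} is $\bigcup_i\lambda^6Q_i$.

\begin{Lem}\label{lem:one}
Suppose that the cubes $\lambda^5Q_i$ of a chain are clean and contain neither $x$ nor $y$. If $Q_n$ has radius $r$ and $v\in Q_n$, then
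\begin{equation}
\bP[x\ct Q_1]\le C^n\frac{\bP[x\ct v]}{\sqrt{g(r)}},\qquad
\bP[x\ct Q_1,\,y\ct Q_n]\le C^n\bP[x\ct y].
\end{equation}
The same holds for red.
\end{Lem}

\begin{proof}
Reveal the union $\mathcal R$ of the red clusters meeting the complement of $\bigcup_i\lambda^5Q_i$. By \eqref{eq:block} and positive association, requiring that $\mathcal R$ avoid every $\lambda^4Q_i$ costs a factor at most $2^n$ in both left sides. It suffices to prove the inequalities given such an $\mathcal R$.

The conditional law is the model on $H\setminus\mathcal R$, with $\kk_u$ lowered by $J_{uw}$ for each neighbour $w\in\mathcal R$, and with $\kk=-\infty$ outside $\bigcup_i\lambda^5Q_i$. So $\kk\le0$ everywhere. Consequently $(\sigma,-\sigma')$ is a zero-field \emph{ferromagnet} on two layers, and $t$ is the average of the layers. Each $\lambda^3Q_i$ is clean in each layer.

Let $U$ consist of both copies of $Q_1\cup Q_n$. By monotonicity, the left sides are at most $\la t_x\ra^{+U}$ and $\la t_xt_y\ra^{+U}$. Subadditivity, Proposition~\ref{prop:harnack}(iii), and part (i) along the chain give $\la t_x\ra^{+U}\le C^n\la t_xt_v\ra/\sqrt{g(r)}$. This is the first claim. The second follows from the same bound for $y$, \eqref{eq:ghs} and Proposition~\ref{prop:harnack}(ii).
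\end{proof}

\begin{Lem}\label{lem:two}
Let $(Q_i)$ and $(Q'_i)$ be chains of total length $n$, with all $\lambda^6Q_i$ and $\lambda^6Q_i'$ clean. Suppose that their tubes $W,W'$ are disjoint and contain none of $a,b,x,y$. Let $\mathcal E$ be the event that
\begin{itemize}
\item red paths avoiding $W'$ join $a$ to the first and $x$ to the last cube of $(Q_i)$;
\item blue paths avoiding $W$ join $b$ to the first and $y$ to the last cube of $(Q'_i)$.
\end{itemize}
Then $\bP[\mathcal E]\le C^np(ab;xy)$.
\end{Lem}

\begin{proof}
First condition outside $W$, which determines the blue requirement. Say that $W$ is \emph{shielded} if, for each $i$, no blue path joins $\lambda^5Q_i$ to the complement of $\lambda^6Q_i$. This event and the red requirement are increasing. By \eqref{eq:block}, adding the shield to $\mathcal E$ costs at most $2^n$.

Next condition outside $\bigcup_i\lambda^5Q'_i$, which determines the red requirement and the shield. By Lemma~\ref{lem:one}, we may replace the blue requirement by $b\ct y$ at cost $C^n$. Because of the shield, this connection avoids $\bigcup_i\lambda^5Q_i$. Finally condition outside that set, and apply Lemma~\ref{lem:one} to red.
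\end{proof}

\subsection{The gluing theorem}

In the rest of this section $\kk\equiv0$. For $a,b$ on the same side of $\partial\Lambda_\rho$, let
\[
\alpha(ab;\rho)=\bP[a\cs\partial\Lambda_\rho,\ b\ct\partial\Lambda_\rho],
\]
which is symmetric in $a,b$. By mixing, if $\Lambda_{\rho'}$ is clean, $\rho'\ge2\lambda\rho$, $a,b\in\Lambda_\rho$ and $x,y\notin\Lambda_{\rho'}$, then
\begin{equation}\label{eq:easy}
p(ab;xy)\lesssim\alpha(ab;\rho)\,\alpha(xy;\rho').
\end{equation}
The converse is our main technical result.

\begin{Thm}\label{thm:glue}
There is $r_0$ such that the following holds. Let $r_0\le\rho\le\rho'\le N\rho$, let $\Lambda_{\lambda^2\rho'}$ be clean, and let $a,b\in\Lambda_{\rho/\lambda^2}$ and $x,y\notin\Lambda_{\lambda^2\rho'}$. Then
\[
p(ab;xy)\ge c_N\,\alpha(ab;\rho)\,\alpha(xy;\rho').
\]
\end{Thm}

\begin{proof}
We follow the multiscale scheme of Kesten's separation lemma \cite{Kes}. Let $\delta>0$ be a small absolute constant, chosen at the end, and take $r_0$ large in terms of $\delta$. Set $w_0=\rho/\lambda^2$ and $w_k=2^{-k}w_0$. Let $k_*$ be the last $k$ with $\delta w_k\ge K$. Call $|z|-w_0$ the \emph{depth} of $z$.

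For $k\le k_*$ and $w=w_k$, let $\mathcal G_k$ be the event that there is a vertex $z$ such that
\begin{itemize}
\item a red path from $a$ reaches depth $(1-\delta)w$ for the first time at $z$;
\item a blue path from $b$, stopped when it first reaches depth $w$, avoids $z+\Lambda_{3\delta w}$.
\end{itemize}
The ends of these two paths are the \emph{tips}.

\medskip
\noindent\emph{Step 1: separation.} Let $\varepsilon=2\varrho(1/(12\delta))$. We claim that
\begin{equation}\label{eq:separate}
\alpha(ab;\rho)\le C_{\delta,N}\sum_{k\le k_*}(C\varepsilon)^k\,\bP[\mathcal G_k].
\end{equation}
Contract $\partial\Lambda_\rho$ and everything beyond it to a red vertex $o$, and call the new law $\bP'$. By mixing, $\bP$ and $\bP'$ are comparable on the region of depth at most $w_0$. Given that region, the red arm is more likely under $\bP'$. Writing $\mathcal B_k$ for the event that the blue cluster of $b$ reaches depth $w_k$, we get
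\[
\alpha(ab;\rho)\lesssim\bP'[a\cs o,\ \mathcal B_0].
\]

Condition on the set $\mathcal S$ of Lemma~\ref{lem:skeleton}, and fix a red path from $a$ to $o$ in it. Let $z_k$ be its first vertex at depth $(1-\delta)w_k$. Suppose that $\mathcal B_k$ occurs and $\mathcal G_k$ does not. Then $\mathcal B_{k+1}$ occurs, and a blue path joins $z_k+\Lambda_{3\delta w_k}$ to the complement of $z_k+\Lambda_{w_k/4}$. The latter cube lies at depth greater than $w_{k+1}$ and is subclean in the graph without $\mathcal S$. By \eqref{eq:block} and the Markov property,
\[
\bP'[\mathcal B_k\mid\mathcal S]\le\bP'[\mathcal G_k\mid\mathcal S]+\varepsilon\,\bP'[\mathcal B_{k+1}\mid\mathcal S].
\]
Iterate, average over $\mathcal S$ and return to $\bP$. The remainder is at most $C\varepsilon^{k_*+1}$ times the probability that both arms reach depth $w_{k_*+1}$. This depth is bounded in terms of $\delta$, and there are at most $C_{\delta,N}16^{k_*}$ choices for the first vertices of the arms at that depth. For each choice, forcing two disjoint paths of bounded length to be open with the right colours produces $\mathcal G_{k_*}$ at cost $C_\delta$. This proves \eqref{eq:separate}.

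The same argument applies to $x,y$. The depth is then $\lambda^2\rho'-|z|$, the scales $w_k$ are unchanged, and $o$ is the contraction of $\Lambda_{\rho'}$. Call the corresponding events $\mathcal G'_l$.

\medskip
\noindent\emph{Step 2: gluing.} By mixing, $\bP[\mathcal G_k]\bP[\mathcal G'_l]\lesssim\bP[\mathcal G_k\cap\mathcal G'_l]$. Specify cubes of radius $\delta w_k/K$ containing the inner tips, and cubes of radius $\delta w_l/K$ containing the outer tips. There are at most $C_{\delta,N}16^{k+l}$ choices.

Join the two red cubes by one chain and the two blue cubes by another, as follows. On each side, with $w=w_k$ or $w_l$, move both chains directly to depth $(1+\delta)w$. They remain at distance at least $\delta w$. With at most $C_\delta$ further cubes, bring them to depth $2w$, mutual distance of order $w$, and radius $w/K$. From then on, an absolute number of cubes suffices to double the depth, the mutual distance and the radius. Once the depth is of order $w_0$, join the two sides disjointly in the central shell, using at most $C_N$ cubes. The total length is at most $C(k+l)+C_{\delta,N}$, and the tubes are disjoint.

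On each side, the blue tube lies at depth greater than $(1-\delta)w$, so the red path avoids it. The part of the red tube at depth at most $w$ lies in $z+\Lambda_{3\delta w}$, so the blue path avoids it. Lemma~\ref{lem:two} applies and gives
\[
\bP[\mathcal G_k]\,\bP[\mathcal G'_l]\le C_{\delta,N}\,C^{k+l}\,p(ab;xy).
\]
Here and in \eqref{eq:separate}, $C$ depends on neither $\delta$ nor $N$. By Proposition~\ref{prop:rho}, we can choose $\delta$ so small that the resulting sum over $k,l$ converges.
\end{proof}

\subsection{The influence of an edge}

Let $\oa(r)$ and $\ua(r)$ be the supremum and infimum of $\alpha(e;r)$ over edges $e\ni0$ and graphs in which $\Lambda_{\lambda r}$ is clean. Set $\oa(r)=1$ for $r<r_0$.

\begin{Prop}\label{prop:edge}
Let $r\ge r_0$, let $\Lambda_{Kr}$ be clean, $e\ni0$ and $x,y\notin\Lambda_{Kr}$. For $u,v\in\Lambda_r$ and $U\subset\Lambda_{2r}$,
\begin{align}
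\mathcal K(e;xy)&\lesssim\oa(r)\,G(x,y),\label{eq:U1}\\
\mathcal K(e;xy)&\lesssim\oa(r)\,\la\sigma_x;\sigma_0\ra^{+y}/\sqrt{g(r)},\label{eq:U2}\\
\mathcal K(e;xy)&\gtrsim\frac{\ua(r)}{g(r)}\,\mathcal K(uv;xy)\ge\frac{\ua(r)}{g(r)}\,\big|G(u,x)G(v,y)-G(u,y)G(v,x)\big|,\label{eq:L1}\\
\mathcal K(e;xy)&\gtrsim\ua(r)\,\big(G^{/U}(x,y)-G(x,y)\big).\label{eq:L2}
\end{align}
\end{Prop}

\begin{proof}
Let $\alpha'=\alpha(xy;\lambda^3r)$. By \eqref{eq:p}, \eqref{eq:easy} and Theorem~\ref{thm:glue},
\begin{equation}\label{eq:rank}
\mathcal K(e;xy)\asymp p(e;xy)\asymp\alpha(e;r)\,\alpha'.
\end{equation}
By positive association, $\alpha'$ is at most the product of two one-arm probabilities. Lemma~\ref{lem:one} and Proposition~\ref{prop:harnack}(ii) bound this by $CG(x,y)$, which gives \eqref{eq:U1}. For \eqref{eq:U2}, condition $y$ to be red and apply Lemma~\ref{lem:one} to the blue arm from $x$.

By monotonicity, an arm of length $r$ from $u$ has probability at most $\pi_{\beta_c+\theta}(r)$. So $\alpha(uv;2r)\lesssim g(r)$, and \eqref{eq:easy} gives $\mathcal K(uv;xy)\lesssim g(r)\alpha'$. With \eqref{eq:p}, this proves \eqref{eq:L1}.

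Let $F$ be the conditional probability that $\sigma|_U$ is constant given the spins outside $\Lambda_{2\lambda r}$, divided by its mean. By mixing, $F\le C$. Moreover,
\[
G^{/U}(x,y)-G(x,y)=\la\sigma_x\sigma_y;F\ra=\bE\big[(s_xt_y+t_xs_y)(F(\sigma)-F(\sigma'))\big].
\]
If the cluster of $x$ or of $y$ misses $\Lambda_{\lambda^3r}$, flipping its sign reverses the integrand. The expectation is thus at most $C\alpha'$, which gives \eqref{eq:L2}.
\end{proof}

We also record a bound on boundary effects. If $e\ni0$ and $\Lambda_{\lambda r}$ is clean, then
\begin{equation}\label{eq:osc}
\big|\la\sigma_e\mid\text{spins outside }\Lambda_{\lambda r}\ra-\la\sigma_e\ra\big|\lesssim\oa(r).
\end{equation}
Indeed, give two different boundary conditions to $\sigma$ and $\sigma'$. For $e=ab$, the difference of the means of $\sigma_e$ is $2\bE[s_at_b+t_as_b]$. By sign flips, only configurations with two arms to $\partial\Lambda_r$ contribute. By mixing, they have probability at most $C\oa(r)$.

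\begin{Prop}\label{prop:energy}
If $e\ni0$ and $f$ are edges at distance $d\ge K^2r_0$, and $\Lambda_{Kd}$ is clean, then
\begin{equation}\label{eq:ee}
\ua(d/K^2)^2\lesssim\mathcal K(e;f)\lesssim\oa(d/K^2)^2.
\end{equation}
When $\theta=0$, one has $\oa(r)\asymp\ua(r)\asymp\Delta(r)$. Moreover, for $1\le r\le r'$,
\begin{equation}\label{eq:growth}
\Big(\frac r{r'}\Big)^{5/2}\lesssim\frac{r\,g(r')}{r'g(r)}\lesssim\frac{\Delta(r')}{\Delta(r)}\lesssim1 .
\end{equation}
\end{Prop}

\begin{proof}
Let $r=d/K^2$. The upper bound in \eqref{eq:ee} follows from \eqref{eq:p} and mixing. For the lower bound, take $u,v$ near $e$ and $u',v'$ near $f$, with $|u-v|=|u'-v'|=r$. Two applications of \eqref{eq:L1} give $\mathcal K(e;f)\gtrsim\ua(r)^2\mathcal K(uv;u'v')/g(r)^2$. Centre a cube of radius $r/K$ at each of the four points. An arm of a given colour from a centre to the boundary of its cube has probability $q\gtrsim\sqrt{g(r)}$, because $g(r)\lesssim\bP[u\cs v]\lesssim q^2$ by mixing. Mixing and Lemma~\ref{lem:two}, with chains of bounded length, give $p(uv;u'v')\gtrsim g(r)^2$. This proves \eqref{eq:ee}.

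Now let $\theta=0$, so that $\oa\asymp\ua$ by mixing. For $r'>Kr$, apply \eqref{eq:L1} on $\Z^3$ to $x=-r'\e_1$, $u=0$, $v=r\e_1$ and $y=(r'+r)\e_1$. Together with \eqref{eq:U1} at scale $r'/2K$, it gives
\[
\oa(r'/2K)\,g(r')\gtrsim\frac{\oa(r)}{g(r)}\big(g(r')^2-g(r'+r)^2\big)\gtrsim\frac{\oa(r)}{g(r)}\,\frac r{r'}\,g(r')^2 .
\]
The last step uses \eqref{eq:reg} and the convexity of $g$, which follows from \eqref{eq:spec}. Since $\oa$ is non-increasing, it satisfies \eqref{eq:growth}. Then \eqref{eq:ee} shows that $\Delta\asymp\oa$; bounded scales are covered by finite energy.
\end{proof}

In particular, $r^3\Delta(r)$ grows at least like $r^{1/2}$ between any two scales, and
\begin{equation}\label{eq:sum}
\sum_{d\le r}d^2\Delta(d)\lesssim r^3\Delta(r),\qquad \theta L(\theta)^3\Delta(L(\theta))\asymp1\quad(0<\theta\le\beta_c/2).
\end{equation}

\section{Stability below the thermal length}\label{sec:stab}

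We first show that the two-arm probability is stable, and then close the argument by continuity in $\theta$.

\begin{Lem}\label{lem:stab}
There is $c_1>0$ such that, if $(\theta,R)$ is stable and $\theta R^3\Delta(R)\le c_1$, then $\oa(r)\asymp\ua(r)\asymp\Delta(r)$ for $r_0\le r\le R/K$.
\end{Lem}

\begin{proof}
Let $e=ab\ni0$. Take a large free box with couplings $J_f\in[\beta_c-\theta,\beta_c+\theta]$ on the edges meeting $\Lambda_{\lambda r}$, and $\beta_c$ elsewhere. Fix $x\ne y$ just outside $\Lambda_{Kr}$, and let $p_J=p(e;xy)$. By mixing, the factor $\alpha'$ in \eqref{eq:rank} depends on $J$ only through a bounded factor. Likewise, $\alpha(e;r)$ depends on the rest of the graph only through a bounded factor. It therefore suffices to compare $p_J$ with $p_{\beta_c}$.

Let $f$ be an edge meeting $\Lambda_{\lambda r}$, at distance $d$ from $0$. We claim that
\begin{equation}\label{eq:third}
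|\partial_{J_f}\log p_J|\lesssim\oa(d/K).
\end{equation}
The derivative of $p_J$ is the covariance of $s_at_bs_xt_y$ and $\sigma_f+\sigma'_f$. Suppose that $d\ge Kr_0$, and let $Q$ be the cube of radius $d/K$ around $f$. Replace $\sigma_f-\la\sigma_f\ra$ by its conditional mean given the spins outside $\lambda Q$, and do the same for $\sigma'$. By \eqref{eq:osc}, the result is at most $C\oa(d/K)$ in absolute value.

By sign flips, a configuration contributes only if each of $a,x$ is joined in red to the other or to $2\lambda Q$, and the same holds for $b,y$ in blue. There are then two arms from $e$ to $\partial\Lambda_{d/2}$ and two arms from $x,y$ to $\partial\Lambda_{\lambda d}$. By mixing and Theorem~\ref{thm:glue}, this has probability at most $Cp_J$. If $d<Kr_0$, use $|\sigma_f|\le1$ and the two outer arms only, since $\alpha(e;r_0)\ge c$. This proves \eqref{eq:third}.

Integrating from $\beta_c$ to $J$, we find that $\oa(r)/\Delta(r)$ and $\Delta(r)/\ua(r)$ are at most
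\[
C_1\exp\Big(C\theta\sum_{d\le\lambda r}(1+d)^2\,\oa(d/K)\Big).
\]
Increase $C_1$ so that $\oa\le C_1\Delta$ below $r_0$. If $\oa\le3C_1\Delta$ at all scales below $r$, then by \eqref{eq:growth} and \eqref{eq:sum} the exponent is at most $C'\theta R^3\Delta(R)$. This is at most $1$ if $c_1$ is small. The lemma follows by induction on $r$.
\end{proof}

\begin{Prop}\label{prop:stab}
There is $c_0\in(0,c_1]$ such that $(\theta,R)$ is stable whenever $\theta\le\beta_c/2$ and $\theta R^3\Delta(R)\le c_0$.
\end{Prop}

\begin{proof}
For fixed $R$, \eqref{eq:stable} consists of finitely many conditions, continuous in $\theta$. It is enough to assume stability and to improve the constants $2$ and $\frac12$.

By Griffiths' inequality, $\la\sigma_u\sigma_v\ra^+_{\Lambda_R,\beta_c-\theta}$ is at least the correlation on $\Z^3$ with coupling $\beta_c-\theta$ on the edges meeting $\Lambda_R$ and $\beta_c$ elsewhere. Interpolate to $\beta_c$. An edge at distance $d$ from $\{u,v\}$ contributes at most $C\Delta(1+d)$ to the logarithmic derivative. This follows from \eqref{eq:U1} and Lemma~\ref{lem:stab}, or from the Lebowitz and Griffiths inequalities if $d$ is bounded. By \eqref{eq:sum}, the correlation changes by a factor at most $e^{Cc_0}$.

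Next let $r\le R$ and $\beta\in[\beta_c,\beta_c+\theta]$. We bound $\partial_\beta\pi_\beta(r)=\sum_e\mathcal K(e;0\fg)$. As above, the edges of $\Lambda_{r/2}$ contribute at most $Cr^3\Delta(r)\sqrt{g(r)}$. Consider an edge with an endpoint $z$ such that $|z|=r+1-d$ and $1\le d\le r/2+1$. By \eqref{eq:U2}, or by GHS if $d$ is bounded, it contributes at most
\[
C\,\Delta(d)\,\la\sigma_0;\sigma_z\ra^+_{\Lambda_r,\beta}/\sqrt{g(d)} .
\]

Suppose that $z_1=r+1-d$, and let $\bar z$ be the reflection of $z$ in the plane $\{z_1=r+1\}$. The two half-spaces form a pair of Ising configurations in which the plane is red. Identifying red vertices and making further vertices red can only decrease blue connections. Hence
\[
\la\sigma_0;\sigma_z\ra^+_{\Lambda_r,\beta}\le\la\sigma_0\sigma_z\ra_{\beta,0}-\la\sigma_0\sigma_{\bar z}\ra_{\beta,0}.
\]
Use \eqref{eq:spec} with $f(w)=\prod_{i=1}^2(1-|w_i|/2r)_+$. The resulting function of $k$ is convex and decreasing. It is at most $Cr^2g(r)$ at $k=r/4$, by MMS and stability. Since the differences above are nonnegative, their sum over the face is at most $Cdr\,g(r)$. By \eqref{eq:growth} and \eqref{eq:reg}, the remaining edges contribute at most
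\[
C\sum_{d\le r}\frac{\Delta(d)\,d\,r\,g(r)}{\sqrt{g(d)}}\lesssim r^2\Delta(r)\sum_{d\le r}\sqrt{g(d)}\lesssim r^3\Delta(r)\sqrt{g(r)} .
\]
Therefore $\pi_{\beta_c+\theta}(r)\le(1+Cc_0)\pi_{\beta_c}(r)$. Choose $c_0$ small.
\end{proof}

\section{Beyond the correlation length}\label{sec:beyond}

For small $\theta>0$, fix $R\asymp L(\theta)$ satisfying Proposition~\ref{prop:stab}. For $\theta=0$, $R$ may be arbitrarily large. Outside Section~\ref{sec:field}, we set $r=R/K^3$, so that
\begin{equation}\label{eq:unit}
r\asymp L(\theta),\qquad \oa(r)\asymp\ua(r)\asymp\Delta(r)\asymp\frac1{\theta r^3}.
\end{equation}

\subsection{A criterion for long-range order}

Consider the free measure on $[-D,D]\times\Z^2$, where $D\le\infty$. Let $n>Kr$ with $n+Kr<D$, and let $X$ be the average of the spins at $(a,0,0)$, $|a|\le n$. For $|j|\le n$ and $z\in\Z^2$, set $\Gamma_j(z)=\la X\sigma_{(j,z)}\ra$. Let $\gamma_\beta(k)$ and $\Psi_\beta(k)$ be the averages over $j$ of $\Gamma_j(k,0)$ and $\Gamma_j(k,0)^2$. Both decrease in $k$ and increase in $\beta$, and $\Psi\ge\gamma^2$.

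\begin{Lem}\label{lem:blow}
There is $C_2$ such that, if $\beta_0\in[\beta_c-\theta,\beta_c]$ and $n^2\gamma_{\beta_0}(7n)\ge C_2r^2g(r)$, then
\[
\Psi_{\beta_0+\theta/2}(\infty)\ge\tfrac12\gamma_{\beta_0}(7n)^2 .
\]
\end{Lem}

\begin{proof}
Let $k\ge n$, and let $Y$ be the translate of $X$ by $10k\e_2$. Write $X_u=\la X\sigma_u\ra$ and $Y_u=\la Y\sigma_u\ra$. Consider the points $u$ with $|u_1|\le n$, $5k\le u_2\le9k-r$ and $0\le u_3\le k$, and set $v=u+r\e_2$. By MMS, $Y_v\ge Y_u\ge X_u\ge X_v$, so
\[
X_uY_v-X_vY_u\ge\tfrac12(X_u^2-X_v^2).
\]
Apply \eqref{eq:L1} to one edge at each $u$, and average over the spins in $X$ and $Y$. The sum over $u_2$ telescopes. By MMS, its $r$ positive terms are at least $\Gamma_{u_1}(7k,0)^2$, and its $r$ negative terms have size at most $\Gamma_{u_1}(8k,0)^2$. With \eqref{eq:unit}, this gives for $\beta<\beta'$ in $[\beta_c-\theta,\beta_c+\theta]$
\[
\gamma_{\beta'}(7n)\ge\gamma_{\beta'}(10k)\gtrsim\frac{nk}{\theta r^2g(r)}\int_\beta^{\beta'}\big(\Psi_b(7k)-\Psi_b(8k)\big)\,\mathrm db .
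\]
Divide by $k$, and sum over $k_0=n$, $k_{i+1}=\lfloor8k_i/7\rfloor$. The integrands add up to at least $\Psi_b(7n)-\Psi_b(\infty)$.

Suppose that the conclusion fails, and let $W(\beta)=n^2\gamma_\beta(7n)/(r^2g(r))$. We obtain
\[
W(\beta')\ge c\,\frac{\beta'-\beta}\theta\,W(\beta)^2,\qquad \beta_0\le\beta<\beta'\le\beta_0+\theta/2 .
\]
Take $\beta_i=\beta_0+(1-2^{-i})\theta/2$. If $C_2\ge8/c$, induction gives $W(\beta_i)\ge2^iC_2$. This contradicts $\gamma\le1$.
\end{proof}

\begin{Prop}\label{prop:high}
$\xi(\beta_c-\theta,0)\lesssim L(\theta)$.
\end{Prop}

\begin{proof}
Write $G(n)=\la\sigma_0\sigma_{n\e_1}\ra_{\beta_c-\theta,0}$. There is no long-range order at $\beta_c-\theta/2$. Lemma~\ref{lem:blow} with $D=\infty$, MMS and Lemma~\ref{lem:basic} therefore give
\begin{equation}\label{eq:flat}
n^2G(n)\lesssim r^2g(r),\qquad n\ge r .
\end{equation}
Let $P_n=\sum_{k\le n}kG(k)$, so that $P_r\gtrsim r^2g(r)$. If $\nu$ is uniform on $B=\partial\Lambda_n$, then $\min_BG\nu\gtrsim P_n/n^2$ by MMS. Lemma~\ref{lem:sep} yields
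\[
G(k+n)\le C\,\frac{n^2G(n)}{P_n}\,G(k),\qquad k\ge1 .
\]
Suppose that the factor in front of $G(k)$ exceeds $1/2$ for all $n\in[r,N]$. Then $P_n-P_{n-1}\ge cP_n/n$ there, so $N^2G(N)\gtrsim P_N\gtrsim(N/r)^cr^2g(r)$. By \eqref{eq:flat}, $N\lesssim r$. Hence the factor is at most $1/2$ for some $n\lesssim r$.
\end{proof}

\begin{Prop}\label{prop:slab}
There is $D\asymp r$ such that, at $\beta_c+\theta/2$, some vertex $v$ of the free slab $[-D,D]\times\Z^2$, at distance at least $Kr$ from its faces, lies in an infinite FK cluster with probability at least $c\sqrt{g(r)}$. In particular, $M(\beta_c+\theta/2,0)\gtrsim\sqrt{g(r)}$.
\end{Prop}

\begin{proof}
Take $D=\lambda n$. Lemma~\ref{lem:basic} at $\theta=0$ gives $\gamma_{\beta_c}(7n)\gtrsim g(n)$. By \eqref{eq:reg}, $n^2g(n)\gtrsim(n/r)^{1/2}r^2g(r)$. So Lemma~\ref{lem:blow} applies with $\beta_0=\beta_c$ when $n$ is a large constant multiple of $r$. It provides $v$, and points $y$ tending to infinity, all with first coordinate in $[-n,n]$, such that $G(v,y)\gtrsim g(r)$. On the other hand, $G(v,y)$ is at most $C\sqrt{g(r)}$ times the FK probability that $v$ is connected to $y+\Lambda_{r+1}$.
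\end{proof}

\subsection{The mass gap in a field}\label{sec:field}

Let $h_\rho=1/(\rho^3\sqrt{g(\rho)})$. A field of this strength has, up to a constant, the same effect as pinning cubes of radius $\rho$.

\begin{Lem}\label{lem:pin}
Let $H$ be a graph with a ghost. Let $\mathcal Q,\mathcal Q'$ be finite families of cubes of radius $\rho$, those of $\mathcal Q'$ being disjoint. Suppose that each $Q\in\mathcal Q$ is joined to some $Q'\in\mathcal Q'$ by a chain of at most $n$ cubes of radius $\rho$, whose $K$-fold enlargements are clean and do not contain $x$. Suppose that each $Q'$ is used between $1$ and $n$ times. Let $\mathbf h$ be the additional field $h_\rho$ on $\bigcup\mathcal Q'$. Then
\[
m_x^{\bigcup\mathcal Q}-m_x\le C_n\big(m_x(\mathbf h)-m_x\big).
\]
\end{Lem}

\begin{proof}
By GHS, $m_x^{\bigcup\mathcal Q}\le m_x(\mathbf h)+\sum_Q\big(m_x^Q(\mathbf h)-m_x(\mathbf h)\big)$. Fix $Q$. Its term increases if we switch $\mathbf h$ off on the enlarged chain of $Q$. Call the new field $\mathbf h'$.

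Let $F$ be the conditional probability that $\sigma|_Q\equiv1$ given the spins outside $\lambda Q$, divided by its mean. By mixing, $F\le C$. A sign flip and Lemma~\ref{lem:one} give, for every $v\in Q'$,
\[
m_x^Q(\mathbf h')-m_x(\mathbf h')=\bE\big[t_x(F(\sigma)-F(\sigma'))\big]\lesssim\bP[x\ct2\lambda Q]\le C_n\frac{\la\sigma_x;\sigma_v\ra_{\mathbf h'}}{\sqrt{g(\rho)}} .
\]
On the support of $\mathbf h$, GHS gives $m_z(\mathbf h)\le\pi_{\beta_c+\theta}(\rho)+Ch_\rho\rho^3g(\rho)\lesssim\sqrt{g(\rho)}$. By \eqref{eq:dlog}, restoring the field therefore costs at most a factor $C_n$. Average over $v\in Q'$ and sum over $Q$. The total is at most
\[
C_n\sum_v\mathbf h_v\la\sigma_x;\sigma_v\ra_{\mathbf h}\le C_n\big(m_x(\mathbf h)-m_x\big),
\]
by concavity.
\end{proof}

In the next two proofs we set $T=\la\sigma_0\mid\sigma_{n\e_1}=1\ra$, so that $T-M=\la\sigma_0;\sigma_{n\e_1}\ra/(1+M)$. We construct a non-decreasing sequence $(u_j)$ such that
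\begin{equation}\label{eq:rec}
T-u_j\le C(u_{j+1}-u_j),\qquad 1\le j\le n/D-1 .
\end{equation}
This forces $T-u_j\le e^{-c(j-1)}$. If also $u_j\le M$, we conclude that $\xi\lesssim D$.

\begin{Prop}\label{prop:field}
If $|\beta-\beta_c|\le\theta$, $1\le\rho\le R/K$ and $h\ge h_\rho$, then $\xi(\beta,h)\lesssim\rho$.
\end{Prop}

\begin{proof}
By GHS, assume $h=h_\rho$. Let $D=4K\rho$, and let $u_j\le M$ be the magnetisation at $0$ in the plus state with field $h$ on $\Lambda_{jD}$ only. Let $\mathcal Q=\mathcal Q'$ consist of the cubes of a tiling of radius $\rho$ that meet $\partial\Lambda_{(j+1/2)D}$. Starting from the model defining $u_j$, pin these cubes and extend the field to $\Lambda_{(j+1)D}$. The magnetisation at $0$ becomes at least $T$. By GHS, the joint gain is at most the sum of the two separate gains. The second is $u_{j+1}-u_j$, and Lemma~\ref{lem:pin} bounds the first by $C(u_{j+1}-u_j)$. This is \eqref{eq:rec}.
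\end{proof}

\subsection{The mass gap in the ordered phase}

\begin{Prop}\label{prop:low}
$\xi(\beta_c+\theta,0)\lesssim L(\theta)$.
\end{Prop}

\begin{proof}
Let $\beta=\beta_c+\theta$ and $\beta'=\beta_c+\theta/2$. Let $D\asymp r$ exceed both $4Kr$ and the width of the slab in Proposition~\ref{prop:slab}. For a large multiple $N$ of $D$, set
\[
V_j=[-N,jD]\times[-N+jD,N-jD]^2 .
\]
Put free boundary conditions on the \emph{wall} $\{z_1=jD\}$ and plus boundary conditions on the other faces. Use the coupling $\beta'$ within distance $r$ of the wall, and $\beta$ elsewhere. Let $u_j$ be the magnetisation at $0$. It increases with $j$, and $\limsup_{N\to\infty}u_j\le M$. It suffices to prove \eqref{eq:rec} uniformly in $N$.

Let $Q_i$ be the cubes of radius $r$ centred at the points $(jD,w)$ with $w\in D\Z^2$ and $|w|\le N-(j+1)D$. For a set $I$ of indices, let $\varphi(I)$ be the gain in $u_j$ obtained by pinning $\bigcup_{i\in I}Q_i\cap V_j$. Let $\varphi_*$ be its value on the full index set.

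\medskip
\noindent\emph{Step 1: $T-u_j\le C\varphi_*+(u_{j+1}-u_j)$.} In $V_j$, pin the lateral margin of width $D$ and the rest of the plane $\{z_1=jD-2r\}$. The magnetisation at $0$ becomes at least $T$. The gain from the margin is at most $u_{j+1}-u_j$. For the plane, use Lemma~\ref{lem:pin} with $\rho=r/4K$. Let $\mathcal Q$ cover the plane, and let $\mathcal Q'$ contain one cube in each $Q_i\cap V_j$, centred at distance $r/2$ from the wall. The chains have bounded length. A field on $\mathcal Q'$ has less effect than pinning, so this gain is at most $C\varphi_*$. Subadditivity concludes the step.

\medskip
\noindent\emph{Step 2: $\varphi_*\lesssim u_{j+1}-u_j$.} Extend $V_j$ by the slab $\mathbb S=\{jD<z_1\le(j+1)D\}$, keeping the lateral size and the lateral plus boundary. Use the coupling $\beta$ inside the cubes $Q_i$, and $\beta'$ on the other new edges. The magnetisation at $0$ is then at most $u_{j+1}$.

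Let $b\in[\beta',\beta]$ be the coupling inside one cube $Q_i$. By \eqref{eq:L2} and \eqref{eq:unit},
\[
\partial_bG(0,\fg)\ge\frac c\theta\big(G^{/Q_i}(0,\fg)-G(0,\fg)\big),
\]
and $G^{/Q_i}$ does not depend on $b$. So there is an absolute $q>0$ such that the value at $b=\beta$ is at least $(1-q)$ times the value at $b=\beta'$, plus $qG^{/Q_i}(0,\fg)$. This remains true when other cubes are contracted. Treating the cubes in turn, we see that $u_{j+1}$ is at least the mean magnetisation when the cubes have coupling $\beta'$ and are contracted independently with probability $q$.

Delete the edges between $V_j$ and $\mathbb S$, and pass to the FK representation. The configuration in $\mathbb S$ dominates the FK measure $\phi$ of $\mathbb S$ alone, wired on its lateral boundary. By Proposition~\ref{prop:slab} and Proposition~\ref{prop:harnack}(i) along a bounded chain, $\phi[v\leftrightarrow\fg]\gtrsim\sqrt{g(r)}$ for the point $v=(jD+r/2,w)$ of $Q_i$. Since $\phi[v\leftrightarrow\fg]\le\pi_{\beta}(r/4)\,\phi[Q_i\leftrightarrow\fg]$, we get $\phi[Q_i\leftrightarrow\fg]\ge c$.

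Let $I$ be the set of contracted cubes that are joined to $\fg$ in $\mathbb S$. Each index belongs to $I$ with probability at least $cq$. Conditioning on the configuration in $\mathbb S$ gives $u_{j+1}-u_j\ge\mathbb E[\varphi(I)]$. By submodularity,
\[
\varphi(I)\ge\sum_{i\in I}\big(\varphi(\{1,\dots,i\})-\varphi(\{1,\dots,i-1\})\big).
\]
Thus $\mathbb E[\varphi(I)]\ge cq\,\varphi_*$, and \eqref{eq:rec} follows.
\end{proof}

\section{Proofs of the main results}\label{sec:end}

Let $\theta=|\beta-\beta_c|$, and keep $R$ and $r$ as in Section~\ref{sec:beyond}. By \eqref{eq:reg}, $hL'(h)^3\sqrt{g(L'(h))}\asymp1$ for small $h>0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $S(n)=\la\sigma_0;\sigma_{n\e_1}\ra_{\beta,h}$. If $L'(h)\le R/K$, Proposition~\ref{prop:field} gives $\xi\lesssim\ell$. Otherwise $\ell\asymp L(\theta)$, and the same bound follows from GHS and Proposition~\ref{prop:high} or~\ref{prop:low}.

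Let $\rho=L'(h)\wedge(R/K)\asymp\ell$. By GHS,
\begin{equation}\label{eq:Mup}
M\le\pi_{\beta_c+\theta}(\rho)+Ch\rho^3g(\rho)\lesssim\sqrt{g(\ell)}.
\end{equation}
For $n\le\rho$, Lemma~\ref{lem:basic}, GHS and Griffiths' inequality give $cg(n)-M^2\le S(n)\le Cg(n)$. By \eqref{eq:reg}, there is $n_0\asymp\ell$ such that $S(n)\asymp g(n)$ for $n\le2n_0$. For $n\ge2n_0$, the representation \eqref{eq:spec} gives
\[
S(n_0)\Big(\frac{S(2n_0)}{S(n_0)}\Big)^{n/n_0}\le S(n)\le S(n_0)\,e^{-(n-n_0)/\xi}.
\]
With \eqref{eq:reg}, this proves the two-sided bound on the axis, and MMS extends it to all $x$. The estimates on $\xi$ and $\chi$ follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thermo}]
\emph{Magnetisation.} By concavity, $M\ge h\chi\gtrsim h\ell^3g(\ell)$. When $\ell=L'(h)$, this matches \eqref{eq:Mup}. When $\ell=L(\theta)$ and $\beta<\beta_c$, it matches $M\le h\chi(\beta,0)$. When $\ell=L(\theta)$ and $\beta>\beta_c$, combine \eqref{eq:Mup} with Proposition~\ref{prop:slab}.

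\medskip
\noindent\emph{Surface tension.} The ratio $Z^{+-}/Z^{++}$ is the wired FK probability that no open path joins the two halves of the boundary. Close the edges within distance $Kr$ of the curve where these halves meet, at cost $e^{-CNr^2}$. Cover the rest of $\{z_1=0\}$ by $O(N^2/r^2)$ cubes $Q$ of radius $r$. Each is disconnected from the complement of $\lambda Q$ with probability at least $1-2\varrho(\lambda)\ge1/2$. By FKG, $\tau\lesssim r^{-2}$.

For the lower bound we run the argument of \cite{LP} at scale $r$. Contract the two halves of the boundary to $x$ and $y$, so that $\log(Z^{++}/Z^{+-})=2\tanh^{-1}G(x,y)$. The magnetisations under the two boundary conditions are $m^\pm=(G_x\pm G_y)/(1\pm G(x,y))$. Let $f=m^-/m^+$. For $b\in[\beta_c+\theta/2,\beta_c+\theta]$, \eqref{eq:L1} and \eqref{eq:unit} give
\[
\partial_b\log\frac{Z^{++}}{Z^{+-}}\gtrsim\frac1{\theta r^3g(r)}\sum_um^+_um^+_{u+r\e_1}\,|f_u-f_{u+r\e_1}|,
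\]
where $u$ ranges over the points at distance more than $2Kr$ from the boundary. By Proposition~\ref{prop:slab}, $m^+\gtrsim\sqrt{g(r)}$. As $N'\to\infty$ with $N$ fixed, $f_u\to\pm1$ for $u_1$ within $r$ of $\pm N'/2$. Each line parallel to $\e_1$ therefore contributes at least $cr\,g(r)$ to the sum. Integrating over $b$ gives $\tau\gtrsim r^{-2}$.

\medskip
\noindent\emph{Specific heat.} By \eqref{eq:ee} and Lemma~\ref{lem:stab}, $\la\sigma_e;\sigma_f\ra\asymp\Delta(d)^2$ for edges at distance $d\in[K^2r_0,R/K]$. The finitely many closer edges contribute a bounded amount. All terms are nonnegative, so it remains to bound the tail $d>R/K$.

Let $Q,Q'$ be the cubes of radius $2\lambda r$ centred at endpoints $v$ of $e$ and $v'$ of $f$. Apply \eqref{eq:osc} at both edges, and flip the blue clusters meeting $Q$. This gives $\la\sigma_e;\sigma_f\ra\lesssim\Delta(r)^2\,\bP[Q\ct Q']$. Make $Q'$ blue and contract it, and call the new law $\bP'$. Monotonicity, Lemma~\ref{lem:one}, mixing, and Lemma~\ref{lem:one} again give
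\[
\bP[Q\ct Q']\lesssim\frac{\bP'[v\ct Q']}{\sqrt{g(r)}}\lesssim\frac{\bP[v\ct2\lambda Q']}{\sqrt{g(r)}}\lesssim\frac{\la\sigma_v;\sigma_{v'}\ra}{g(r)} .
\]
By Theorem~\ref{thm:main}, the tail is at most $C\Delta(r)^2\chi/g(r)\lesssim r^3\Delta(r)^2$. By \eqref{eq:growth}, this is at most a constant times the claimed sum.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
By Theorem~\ref{thm:main}, $L(\theta)=\theta^{-\nu+o(1)}$. Then \eqref{eq:growth} and \eqref{eq:sum} give $\Delta(n)=n^{1/\nu-3+o(1)}$. By definition, $L'(h)=h^{-2/(5-\eta)+o(1)}$. Substitute these into Theorems~\ref{thm:main} and~\ref{thm:thermo}.
\end{proof}

\end{document}
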